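\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Pinning of bistable reaction-diffusion fronts in weakly random media: Larkin's law for $N=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a balanced bistable reaction-diffusion equation in the plane, driven by a constant force $F$ and perturbed by a centered random field of small amplitude $\delta$. The theory of collective pinning, which goes back to Larkin, predicts that the force needed to move a front is of order $\delta^{4/3}$. We prove this law and identify its constant. For every nontrivial stationary $C^1$-bounded medium with finite range of dependence, there is $\lambda^*\in(0,\infty)$ with the following property. Almost surely, all solutions with compactly supported data stay confined if $F\le(\lambda^*-o(1))\delta^{4/3}$, whereas large data spread linearly in time if $F\ge(\lambda^*+o(1))\delta^{4/3}$. The constant depends on the medium only through its covariance. It is given by the largest mean acceleration of a particle in a Gaussian force field when braking is allowed.
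\end{abstract}

\section{Introduction}

This paper deals with the equation
\begin{equation}\label{eq}
u_t-\Delta u=f(u)+\big(F+\delta\eta(z)\big)g(u),\qquad t>0,\ z\in\R^2,
\end{equation}
where $F\in\R$ is a driving force, $\delta>0$ is small and $\eta$ is a random field. We work under four hypotheses.
\begin{itemize}
\item[(A1)] $f\in C^\infty(\R)$ is bistable and balanced: $f(0)=f(1)=0$, $f'(0)<0$, $f'(1)<0$, $f<0$ on $(0,u_*)$ and $f>0$ on $(u_*,1)$ for some $u_*\in(0,1)$, and $\int_0^1f=0$.
\item[(A2)] $g\in C^\infty(\R)$, $g(0)=g(1)=0$, $g\ge0$ on $[0,1]$ and $\int_0^1g>0$.
\item[(A3)] The law of $\eta$ is invariant under the translations of $\R^2$, $\E\eta(0)=0$, $\E\eta(0)^2>0$, and $\|\eta\|_{C^1(\R^2)}$ is bounded by a deterministic constant.
\item[(A4)] The restrictions of $\eta$ to two sets at distance at least $1$ are independent.
\end{itemize}
Initial values $u_0$ are measurable and take values in $[0,1]$. The model case is the cubic reaction
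\[
u(1-u)(u-\vartheta(z)),\qquad \vartheta(z)=\tfrac12-F-\delta\eta(z).
\]
An admissible $\eta$ is obtained by mollifying and centering the indicator function of a Poisson union of small disks.

We begin with earlier work. If $\delta=0$, every small $F>0$ produces a planar front by which $1$ invades $0$, see Fife and McLeod \cite{FM}. In periodic media a front can be blocked although the mean force is positive \cite{X,DR}. Dirr and Yip \cite{DY} studied the resulting threshold for weak periodic heterogeneities. When moving pulsating fronts exist in all directions, they can be glued into curved fronts. This was done by Guo, Li, Liu and Wang \cite{GLLW} in the plane and by Guo and Wang \cite{GW} in every dimension, extending the homogeneous construction of \cite{NT}. In multidimensional random media, homogenization results such as \cite{LZ,ZZ} concern ignition reactions, whose fronts are not pinned.

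The size of the threshold in a weakly random medium has long been predicted in physics. The argument is due to Larkin \cite{La}, see also \cite{Lab,LO}, and it was applied to fronts and domain walls in \cite{Fe,BA}. A piece of front of length $\ell$ feels an average random force of order $\delta\ell^{-1/2}$. Displacing it by its own width creates a curvature of order $\ell^{-2}$. These balance at the Larkin length $\ell=\delta^{-2/3}$, which suggests the critical force
\begin{equation}\label{larkin}
F_c\approx\delta^{4/3}.
\end{equation}
This is far below the amplitude $\delta$ of the disorder.

Rigorous work on random pinning has mostly concerned interface models. Dirr, Dondl and Scheutzow \cite{DDS} proved by percolation that random obstacles can hold a positive force, and obstacles of zero mean were treated in \cite{DJS}. Large forces were shown to exclude pinning in \cite{CDL} and to give a positive speed in \cite{DS}. Criteria for ballistic motion are given in \cite{BT,FI2}, and quantitative homogenization is studied in \cite{FI1}. The closest result on the size of a threshold that we know is due to Courte, Dondl and Ortiz \cite{CDO}. For a curve moving through sparse obstacles, they bound the threshold above and below by multiples of the square root of the obstacle density. There the curve is held by individual obstacles, while \eqref{larkin} comes from fluctuations of a dense medium. We know of no proof of \eqref{larkin}, even at the level of the exponent, for \eqref{eq} or for its interface approximations.

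Our aim is to prove \eqref{larkin} with an exact constant, which we now define. Let $\phi$ be the standing front,
\[
\phi''+f(\phi)=0,\qquad \phi(-\infty)=1,\quad\phi(0)=\tfrac12,\quad\phi(+\infty)=0,\quad \phi'<0,
\]
and put
\[
\psi=\frac{g(\phi)|\phi'|}{\|\phi'\|_{L^2}^2},\qquad \beta=\int_\R\psi>0,\qquad \Gamma(z)=\E[\eta(0)\eta(z)].
\]
For $e\in\mathbb S^1$, let $e^\perp$ be a unit vector orthogonal to $e$ and set
\begin{equation}\label{cov}
\cC_e(r)=\int_{\R^3}\Gamma\big(xe^\perp+(r+\xi-\xi')e\big)\psi(\xi)\psi(\xi')\,dx\,d\xi\,d\xi'.
\end{equation}
Let $W(s,y)$ be the centered Gaussian field with covariance $\min(s,s')\,\cC_e(y-y')$. It is Brownian in $s$ and smooth in $y$. Consider a particle driven by it:
\begin{equation}\label{sde}
dy=v\,ds,\qquad dv=W(ds,y).
\end{equation}
The particle may \emph{brake}: at each time $i=0,1,2,\dots$ its velocity may be lowered by any amount $k_i\ge0$, chosen with full knowledge of $W$. Let $V_m$ be the supremum of the velocities reached at time $m\in\mathbb N$ from $(y,v)=(0,0)$, and define
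\begin{equation}\label{Lambda}
\Lambda(e)=\sup_{m\ge1}\frac{\E V_m}{m},\qquad \Lambda^*=\sup_{e\in\mathbb S^1}\Lambda(e).
\end{equation}

Our main result locates the threshold.

\begin{theorem}\label{main}
Assume (A1)--(A4). Then $0<\Lambda^*<\infty$, and the following hold.
\begin{itemize}
\item[(i)] Let $\lambda<\Lambda^*$. If $\delta$ is small enough and $\beta F\le\lambda\delta^{4/3}$, then almost surely, for every compactly supported $u_0$, the set
\[
\Big\{z\in\R^2;\ \sup_{t>0}u(t,z)>\delta\Big\}
\]
is bounded.
\item[(ii)] Let $\lambda>\Lambda^*$ and $\eps>0$. If $\delta$ is small enough and $\beta F\ge\lambda\delta^{4/3}$, there are a deterministic $\gamma>0$ and an almost surely finite radius $\rho$ such that every solution with $u_0\ge1-\delta^2$ in $B(0,\rho)$ satisfies
\[
\liminf_{t\to\infty}\frac{\big|\{z\in B(0,\gamma t);\ u(t,z)\ge1-\delta\}\big|}{|B(0,\gamma t)|}\ge1-\eps.
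\]
\end{itemize}
\end{theorem}

Thus the largest force that confines and the smallest force that gives linear spreading are both
\[
\big(\Lambda^*/\beta+o(1)\big)\,\delta^{4/3}\qquad\text{as }\delta\to0.
\]
Part (i) is deduced from the pinning of planar fronts.

\begin{theorem}\label{planar}
Assume (A1)--(A4), and let $e_0\in\mathbb S^1$ and $\lambda<\Lambda(e_0)$. There are $\delta_0>0$ and a neighborhood $\mathcal O$ of $e_0$ such that, for $e\in\mathcal O$, $\delta<\delta_0$ and $\beta F\le\lambda\delta^{4/3}$, the following holds almost surely. For every $\rho\in\R$ there is a random $C<\infty$ such that, if $u_0=0$ in $\{z\cdot e>\rho\}$, then
\[
u(t,z)\le\delta\qquad\text{for all }t>0\text{ and all $z$ with }z\cdot e\ge C\log(2+|z|).
\]
\end{theorem}

A few comments are in order. The constant depends on $\eta$ only through $\Gamma$, although $\eta$ is not Gaussian. No isotropy is assumed, and the hardest direction decides: two nearby pinned directions and their opposites enclose a parallelogram. The substitution $u\mapsto1-u$ leaves $\beta$ and $\cC_e$ unchanged, so the retreat of the state $1$ has the opposite threshold to leading order. The invaded set in (ii) is allowed to have holes because the medium may contain large regions where $F+\delta\eta<0$. We give no estimate of $\gamma$, and we do not treat dimensions $N\ge3$.

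The barriers resemble those of \cite{GW}. A front is bent along a curve that varies on a long scale, and its profile is adapted to the curve and to the medium. As in \cite{GW}, a small, slowly varying term absorbs the errors in the tails, and fronts with different directions are combined by a minimum or a maximum. In \cite{GW} the curve is prescribed. Here it has to be found from the medium, as a trajectory of a random second order equation that approximates \eqref{sde}. Braked trajectories give supersolutions and unbraked ones give subsolutions. The two resulting thresholds agree because $V_m$ is concentrated. We derive this from braking and from the statistical tilt symmetry known in physics \cite{SVBO}. The use of Lipschitz percolation for pinning comes from \cite{DDS}, and counting paths to exclude pinning goes back to \cite{CDL}.

Section 2 collects the tools and builds sub- and supersolutions from suitable curves. Section 3 proves Theorem \ref{planar} and Theorem \ref{main}(i), and Section 4 proves Theorem \ref{main}(ii). Three lemmas of Section 2 are proved in the appendix.

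\section{Preliminaries}

Since $g\ge0$, solutions are nondecreasing in $F$. We therefore assume that $\beta F=\lambda\delta^{4/3}$ with $\lambda$ fixed. Throughout, $\delta$ is small and
\begin{equation}\label{scales}
L=\delta^{-2/3},\qquad n=\delta^{-1/40},\qquad w=nL,\qquad R=\lceil\delta^{-2}\rceil,\qquad q=\delta^{3/2}.
\end{equation}
Note that $w^2/R\to0$. Constants $C$ are deterministic and independent of $\delta$ unless stated otherwise. An event has \emph{overwhelming probability} if its complement has probability $O(\delta^k)$ for every $k$, uniformly in the parameters involved. We write
\[
\cE[U]=\Delta U+f(U)+(F+\delta\eta)g(U).
\]

A \emph{frame} $(a,e)\in\R^2\times\mathbb S^1$ defines coordinates by $z=a+xe^\perp+ye$. Fix a smooth cutoff $\chi$ equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. The force felt by a front in this frame is
\begin{equation}\label{zeta}
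\zeta(x,y)=\int_\R\eta\big(a+xe^\perp+(y+\xi)e\big)\psi(\xi)\chi(\xi/w)\,d\xi .
\end{equation}
It is centered, and it is bounded together with all its $y$-derivatives.

\subsection{Bent fronts and three percolation results}

The first lemma reduces $\cE$ to an ordinary differential operator acting on curves.

\begin{lemma}\label{profile}
Let $h\in C^2([-w,w])$ satisfy $|h'|+|h''|\le\delta^{3/5}$, and put $\xi=y-h(x)$. There is a function $U_h$ of class $C^2$ on $\{|x|\le w\}$ such that
\begin{gather}
|U_h-\phi(\xi)|\le C\delta\sqrt{\phi(\xi)(1-\phi(\xi))},\label{tail}\\
\cE[U_h]=\big(h''+\beta F+\delta\zeta(x,h)\big)|\phi'(\xi)|+O(\delta^{8/5}).\label{resid}
\end{gather}
It depends continuously, for locally uniform convergence, on $a$ and on $h\in C^1([-w,w])$.
\end{lemma}

By \eqref{tail}, $-C\delta^2\le U_h\le1+C\delta^2$. Moreover, $U_h$ is within $\delta^{10}$ of $1$ if $\xi\le-n$, and within $\delta^{10}$ of $0$ if $\xi\ge n$.

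We shall use three published results on percolation in $\Z^2$.
\begin{itemize}
\item[(P1)] \cite{LSS} Given $r<\infty$ and $p<1$, there is $p'<1$ such that every site or bond percolation with range of dependence $r$ and marginals at least $p'$ dominates Bernoulli percolation with parameter $p$.
\item[(P2)] \cite{DDGHS} For Bernoulli site percolation with $p$ close to $1$, there is almost surely a stationary function $\ell:\Z\to\mathbb N$ such that all sites $(i,\ell(i))$ are open, $|\ell(i+1)-\ell(i)|\le1$, and $\ell(0)$ has an exponential tail.
\item[(P3)] \cite{AP} For supercritical Bernoulli bond percolation there is a constant $C_p$ such that, almost surely, the graph distance from any fixed site of the infinite cluster to a site $j$ of that cluster is at most $C_p|j|$ for all large $|j|$.
\end{itemize}

\subsection{Curves in a random force field}

Fix a frame and $\mu\in\R$. In the variable $X=x/L$, with dots denoting $X$-derivatives, the equation $h''+\mu\delta^{4/3}+\delta\zeta(x,h)=0$ becomes
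\begin{equation}\label{ode}
\ddot h=-\mu+\Xi(X,h),\qquad \Xi(X,h)=-L^{1/2}\zeta(LX,h).
\end{equation}
Let $\cF_X$ be the $\sigma$-field generated by $\eta$ on $\{x\le LX\}$.

We study \eqref{ode} on a block $[X_0,X_0+m]$, with $m\in\mathbb N$ fixed. Let $(h_0,p_0)$ be $\cF_{X_0}$-measurable and put $b(s)=h_0+p_0s-\mu s^2/2$. Writing $h(X_0+s)=b(s)+y(s)$, we get
\begin{equation}\label{block}
\ddot y=\Xi(X_0+s,b(s)+y).
\end{equation}
Fix $K\ge0$. For $\pi=(y_0,v_0,k_0,\dots,k_{m-1})\in[0,1]^2\times[0,K]^m$, let $y_\pi$ be the solution of \eqref{block} that starts from $(y_0,v_0)$ and whose velocity is lowered by $k_i$ at time $i$. Set
\[
D^\delta=\sup_{\pi}\sup_{s\le m}|\dot y_\pi(s)-v_0|,\qquad Y^\delta=\sup_\pi\dot y_\pi(m),\qquad V^\delta=\sup_{\pi:\,y_0=v_0=0}\dot y_\pi(m).
\]
Then $|Y^\delta|,|V^\delta|\le1+D^\delta$. The same three quantities for \eqref{sde} are denoted by $D_m^K$, $Y_m^K$ and $V_m^K$.

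\begin{lemma}\label{approx}
(i) For every $\theta>0$ we have $\E[e^{\theta D^\delta}\mid\cF_{X_0}]\le C(\theta,m,K)$, uniformly in $\delta$, the frame, $X_0$, $h_0$ and $p_0$.

(ii) As $(\delta,e)\to(0,e_0)$, the conditional law of $(D^\delta,Y^\delta,V^\delta)$ given $\cF_{X_0}$ converges to the law of $(D_m^K,Y_m^K,V_m^K)$ for the covariance $\cC_{e_0}$. On the event $\{|p_0|\le\delta^{-1/20}\}$, the convergence is uniform in $a$, $X_0$, $h_0$, $p_0$ and the conditioning.
\end{lemma}

Together, (i) and (ii) give uniform convergence of the conditional expectations of continuous functions of $(D^\delta,Y^\delta,V^\delta)$ with at most exponential growth.

\begin{lemma}\label{constant}
(i) We have $\Lambda(e)=\Lambda(-e)=\sup_{m,K}m^{-1}\E V_m^K$ and $0<\Lambda^*<\infty$.

(ii) For every $e\in\mathbb S^1$ and $\eps>0$, there are $m\in\mathbb N$ and $\theta>0$ such that
\begin{equation}\label{annealed}
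\E\big[12m(1+D_m^0)^2\exp(\theta Y_m^0)\big]<\exp\big(\theta(\Lambda(e)+\eps)m\big).
\end{equation}
\end{lemma}

\subsection{Supersolutions and subsolutions}

Fix $\kappa>0$, to be chosen in Sections 3 and 4, and put $H=\kappa n^2$.

\begin{definition}\label{arcs}
Let $h\in C^2([-w,w])$ satisfy $|h'|+|h''|<\delta^{3/5}$ and $|h(0)|<H$. We call $h$ an \emph{upper arc} in the frame $(a,e)$ if
\[
h''+\beta F+\delta\zeta(x,h)<-\delta^{7/5}\ \text{ on }[-w,w],\qquad h>3H\ \text{ for }w/2\le|x|\le w,
\]
and a \emph{lower arc} if
\[
h''+\beta F+\delta\zeta(x,h)>\delta^{7/5}\ \text{ on }[-w,w],\qquad h<-3H\ \text{ for }w/2\le|x|\le w.
\]
\end{definition}

Arcs satisfy $\sup|h|=o(w)$. Hence the existence of an arc in $(a,e)$ depends only on $\eta$ in $B(a,3w)$.

Let $\Omega$ be either a disk of radius in $[R,6R]$, or the region above a graph $y=\varphi(x)$ with $|\varphi'|\le1$ and $|\varphi''|\le C/R$. Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$. Take a locally finite family of points $a_i\in\partial\Omega$ such that every point of $\partial\Omega$ is within distance $1$ of one of them, and let $\nu_i$ be the inner normal at $a_i$. Given an arc $h_i$ at each $a_i$, define
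\[
U_i^\pm(z)=U_{h_i}(z)\pm q\Big(1+\frac{|z-a_i|^2}{w^2}\Big),\qquad z\in\overline B(a_i,w).
\]
In the next lemma, $U_i^\pm$ is counted only on $\overline B(a_i,w)$, and the constants $\frac32q$ and $1-\frac32q$ are counted only on $\{d\ge w/4\}$.

\begin{lemma}\label{glue}
(i) Suppose that each $h_i$ is an upper arc in the frame $(a_i,\nu_i)$, and let
\[
\overline u=\min\big\{1,\ \tfrac32q,\ \min_iU_i^+\big\}.
\]
Near every point, $\overline u$ is the minimum of finitely many $C^2$ functions, each of which equals $1$ or satisfies $\cE<0$. Moreover, $\overline u\ge q/2$, $\overline u=1$ on $\{d<-w\}$, and $\overline u\le\frac32q$ on $\{d\ge w/4\}$.

(ii) Suppose that each $h_i$ is a lower arc in the frame $(a_i,-\nu_i)$, and let
\[
\underline u=\max\big\{0,\ 1-\tfrac32q,\ \max_iU_i^-\big\}.
\]
Near every point, $\underline u$ is the maximum of finitely many $C^2$ functions, each of which equals $0$ or satisfies $\cE>0$. Moreover, $\underline u\le1-q/2$, $\underline u=0$ on $\{d<-w\}$, and $\underline u\ge1-\frac32q$ on $\{d\ge w/4\}$. If the radius of the disk $\Omega$, the points $a_i$ and the arcs vary continuously, with fixed normals, then so does $\underline u$ in the uniform norm.
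\end{lemma}

\begin{proof}
\textbf{Step 1: each piece is a strict supersolution.} There are $\sigma,\mu_0>0$ such that the $u$-derivative of the right side of \eqref{eq} is at most $-\mu_0$ when $u$ is within $\sigma$ of $0$ or $1$. In particular $\cE[\frac32q]<0$. Choose $\xi_0$ such that $\phi(\xi)$ is within $\sigma/2$ of $0$ or $1$ for $|\xi|\ge\xi_0$. By Lemma \ref{profile},
\[
\cE[U_i^+]\le
\begin{cases}
C\delta^{8/5}+4q/w^2-\mu_0q,&|\xi|\ge\xi_0,\\[2pt]
-\delta^{7/5}\min_{[-\xi_0,\xi_0]}|\phi'|+C\delta^{8/5}+Cq,&|\xi|\le\xi_0.
\end{cases}
\]
Both bounds are negative, because $\delta^{8/5}\ll q\ll\delta^{7/5}$.

\textbf{Step 2: no piece is active on the boundary of its domain.} Since $w^2/R\to0$, the coordinate $y$ of the frame $(a_i,\nu_i)$ equals $d+o(1)$ on $\overline B(a_i,w)$. We first show that
\begin{equation}\label{cover}
\text{if }2H\le d(z)\le\tfrac w2+1,\text{ then }z\in B(a_j,w)\text{ and }U_j^+(z)<\tfrac32q\text{ for some }j.
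\end{equation}
Take $a_j$ within distance $1$ of the projection of $z$ on $\partial\Omega$. In its frame we have $|x|\le2$, so $y-h_j(x)\ge H-2\ge n$. Therefore $U_j^+(z)\le\delta^{10}+(\frac54+o(1))q$, which proves \eqref{cover}.

By \eqref{cover}, the constant $\frac32q$ is not active on $\{d=w/4\}$. Now let $z\in\partial B(a_i,w)$, so that $U_i^+(z)\ge2q-C\delta^2>\frac32q$. Use the coordinates of the frame $(a_i,\nu_i)$.
\begin{itemize}
\item If $y\ge w/2$, then $d(z)>w/4$ and the constant $\frac32q$ is smaller than $U_i^+(z)$.
\item If $y\le-w/2$, then $y-h_i(x)\le-n$ and $U_i^+(z)>1$.
\item If $|y|<w/2$ and $d(z)\ge2H$, then \eqref{cover} provides a smaller piece.
\item If $|y|<w/2$ and $d(z)<2H$, then $|x|>w/2$ and $h_i(x)>3H$. So $y-h_i(x)\le-n$ and $U_i^+(z)>1$.
\end{itemize}
In each case, a strictly smaller piece is defined in a neighborhood of $z$. This proves the local description of $\overline u$. The three bounds follow from the definition and \eqref{tail}.

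\textbf{Step 3: the subsolution.} Steps 1 and 2 apply to $1-U_i^-$, with $y$ and $h_i$ replaced by $-y$ and $-h_i$. Each piece is strictly inactive on the boundary of its domain, so the continuity statement follows from that of Lemma \ref{profile}.
\end{proof}

\section{Pinning of fronts}

We first construct upper arcs, by braking optimally on each block.

\begin{lemma}\label{upper}
Let $\lambda<\Lambda(e_0)$. There are $\kappa>0$ and a neighborhood $\mathcal O_0$ of $e_0$ such that, for every frame $(a,e)$ with $e\in\mathcal O_0$, an upper arc exists with overwhelming probability.
\end{lemma}

\begin{proof}
\textbf{Step 1: a curve with concave corners.} Take $\mu\in(\lambda,\Lambda(e_0))$. By Lemma \ref{constant}(i), there are $m$ and $K$ such that
\[
\alpha:=m^{-1}\E V_m^K-\mu>0
\]
for the covariance $\cC_{e_0}$. By Lemma \ref{approx}, we can choose $\mathcal O_0$ so that, for small $\delta$ and $e\in\mathcal O_0$,
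\begin{equation}\label{gain}
\big|\E[V^\delta-\mu m\mid\cF_{X_0}]-\alpha m\big|\le10^{-3}\alpha m\qquad\text{on }\{|p_0|\le\delta^{-1/20}\}.
\end{equation}

Start at $X_0=-n$ with $h=\alpha n^2/2$ and $\dot h=-\alpha n$, and solve \eqref{ode} on consecutive blocks of length $m$ until $X$ exceeds $n+1$. On each block, let $(h_0,p_0)$ be the current state and use the lexicographically smallest braking vector in $[0,K]^m$ that attains $V^\delta$. The state at the end of a block $[X_0,X_0+m]$ is $\cF_{X_0+m}$-measurable, and the slope has increased by $V^\delta-\mu m$.

By Lemma \ref{approx}(i), with overwhelming probability $D^\delta\le\sqrt n$ on all blocks. In that case $|\dot h|\le Cn^{3/2}\le\delta^{-1/20}$ throughout, so \eqref{gain} applies on every block. The slope increments minus their conditional means are martingale differences with bounded moments of every order. By Burkholder's inequality, their partial sums are at most $n^{2/3}$ in absolute value with overwhelming probability. It follows that, with overwhelming probability,
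\[
|\dot h(X)-\alpha X|\le\frac{\alpha n}{400},\qquad \Big|h(X)-\frac{\alpha X^2}{2}\Big|\le\frac{\alpha n^2}{190}\qquad\text{for }|X|\le n .
\]
Take $\kappa=\alpha/100$. Then $|h(0)|<H-1$, and $h>3H+1$ for $n/2\le|X|\le n$.

\textbf{Step 2: rounding the corners.} Return to the variable $x$. The curve has corners at points $x_i$ that are at least $L$ apart, and $h'$ drops by $k_i/L\le K/L$ at $x_i$. Let $\varrho$ be a smooth even probability density supported in $[-1,1]$. The function $\tau=\varrho*x_+-x_+$ is supported in $[-1,1]$. Put
\[
\widetilde h(x)=h(x)-\sum_i\frac{k_i}{L}\,\tau(x-x_i).
\]
Then $\widetilde h\in C^2$, $|\widetilde h-h|\le C/L$ and
\[
\widetilde h''=-\mu\delta^{4/3}-\delta\zeta(x,h)-\sum_i\frac{k_i}{L}\varrho(x-x_i).
\]
Consequently $|\widetilde h'|+|\widetilde h''|\le Cn/L<\delta^{3/5}$ and
\[
\widetilde h''+\beta F+\delta\zeta(x,\widetilde h)\le-(\mu-\lambda)\delta^{4/3}+C\delta^{5/3}<-\delta^{7/5}.
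\]
So $\widetilde h$ is an upper arc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{planar}]
Choose a neighborhood $\mathcal O$ of $e_0$ and $\iota\in(0,1)$ such that $\mathcal O_0$ contains every unit vector making an angle at most $\iota$ with an element of $\mathcal O$. Fix $e\in\mathcal O$ and use the coordinates of the frame $(0,e)$.

\textbf{Step 1: good sites.} Let $\ell:\Z\to\Z$ satisfy $|\ell(i+1)-\ell(i)|\le1$. Interpolate linearly between the points $(iR,\iota R\ell(i))$, and convolve with $\frac2R\varrho(\frac2R\,\cdot)$. The resulting function $\varphi$ satisfies $|\varphi'|\le\iota$ and $|\varphi''|\le C/R$. Mark the points of its graph whose abscissa lies in $\frac12\Z$. The upward normals at these points belong to $\mathcal O_0$.

On $\{|x-iR|\le R/2\}$, the function $\varphi$ is determined by $\ell(i-1)$, $\ell(i)$ and $\ell(i+1)$. Once $\ell(i)=j$ is given, there are nine possibilities. Call $(i,j)$ \emph{good} if, for all nine, there is an upper arc at every marked point with $|x-iR|\le R/2$, in the frame given by the upward normal.

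This involves $O(R)$ deterministic frames. By Lemma \ref{upper}, the probability that a site is good tends to $1$ as $\delta\to0$, uniformly. The event depends only on $\eta$ within distance $2R$ of $(iR,\iota Rj)$. So the range of dependence of the good sites is bounded in terms of $\iota$.

\textbf{Step 2: the barrier.} It suffices to consider $\rho\in\Z$. Take an integer $j_0$ with $\iota Rj_0\ge\rho+2w$, and apply (P1) and (P2) to the sites with $j>j_0$. For small $\delta$, there is almost surely a function $\ell>j_0$ as in Step 1 such that every site $(i,\ell(i))$ is good. By the Borel--Cantelli lemma, $\ell(i)\le C\log(2+|i|)$ with a random constant $C$.

Apply Lemma \ref{glue}(i) to the region above the corresponding graph. It gives a stationary supersolution $\overline u>0$ which equals $1$ on $\{y\le\rho\}$ and is at most $\frac32q$ on $\{y\ge\varphi(x)+w\}$. Since $u_0\le\overline u$, the comparison principle gives $u(t,\cdot)\le\overline u$ for all $t>0$. As $\frac32q<\delta$, the theorem follows.
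\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Choose $e_0$ with $\Lambda(e_0)=\Lambda(-e_0)>\lambda$. Take two nonparallel unit vectors $e_1,e_2$ so close to $e_0$ that Theorem \ref{planar} applies in the four directions $\pm e_1,\pm e_2$. If $u_0$ has compact support and $\sup_tu(t,z)>\delta$, then
\[
|z\cdot e_1|+|z\cdot e_2|\le C\log(2+|z|)
\]
for a random constant $C$. This inequality defines a bounded set.
\end{proof}

\section{Propagation of fronts}

In this section $\lambda>\Lambda^*$. Choose $\eps_0>0$ such that $\mu:=\Lambda^*+2\eps_0<\lambda$, and put $\kappa=\eps_0/27$. For a frame $(a,e)$, let $h_{a,e}$ be the solution on $[-w,w]$ of
\[
h''+\mu\delta^{4/3}+\delta\zeta(x,h)=0,\qquad h(0)=h'(0)=0.
\]
It depends continuously on $a$. We show that a whole segment of these curves bends downwards.

\begin{lemma}\label{lower}
For every frame $(a,e)$, with overwhelming probability, $h_{a+re,e}$ is a lower arc in the frame $(a+re,e)$ for all $r\in[0,1)$.
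\end{lemma}

\begin{proof}
By Lemma \ref{constant}(ii), Lemma \ref{approx} and compactness, we can cover $\mathbb S^1$ by finitely many open sets, each with its own $m$ and $\theta$, on which
\begin{equation}\label{step}
\E\big[12m(1+D^\delta)^2\exp(\theta Y^\delta)\mid\cF_{X_0}\big]\le\exp\big(\theta(\Lambda^*+\eps_0)m\big)
\end{equation}
for small $\delta$, $K=0$ and $|p_0|\le\delta^{-1/20}$.

In the frame $(a,e)$, the curves in question are the solutions of \eqref{ode} with $h(0)=r$ and $\dot h(0)=0$. We treat $X\ge0$. The case $X\le0$ follows by reversing $e^\perp$, which does not change $\cC_e$.

\textbf{Step 1: a rough bound.} For $j\in\Z^2$, let $Q_j=j+[0,1)^2$, viewed in the $(h,\dot h)$-plane. Let $D_i(j)$ and $Y_i(j)$ be the variables $D^\delta$ and $Y^\delta$ for the block $[(i-1)m,im]$, with $(h_0,p_0)=j$ and $K=0$. By Lemma \ref{approx}(i), with overwhelming probability,
\begin{equation}\label{rough}
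D_i(j)\le\sqrt n\qquad\text{for all }1\le i\le n+1\text{ and }|j|\le n^3.
\end{equation}
On this event, induction over the blocks shows that all our solutions satisfy $|\dot h|\le Cn^{3/2}$ and $|h|\le Cn^{5/2}$ on $[0,n]$.

\textbf{Step 2: counting paths.} The flow of \eqref{ode} over the $i$th block maps $Q_j$ into a rectangle with sides $1+m(1+2D_i(j))$ and $1+2D_i(j)$. So the image meets at most $12m(1+D_i(j))^2$ squares $Q_{j'}$, and each of them satisfies
\[
j'_2\le j_2+Y_i(j)-\mu m .
\]
Call $(j^0,\dots,j^i)$ a \emph{path} if $j^0=0$, $|j^l_2|\le\delta^{-1/20}$ for all $l$, and $Q_{j^l}$ meets the image of $Q_{j^{l-1}}$ over the $l$th block for $1\le l\le i$. Let $Z_i$ be the sum of $\exp(\theta j_2^i)$ over all such paths. The set of these paths is $\cF_{im}$-measurable. Hence \eqref{step} gives
\[
\E[Z_i\mid\cF_{(i-1)m}]\le e^{-\theta\eps_0m}Z_{i-1},\qquad\text{and so}\qquad \E Z_i\le e^{-\theta\eps_0mi}.
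\]
By Markov's inequality, with overwhelming probability every path with $i\le n+1$ satisfies $j_2^i\le-\eps_0mi+\sqrt n$.

\textbf{Step 3: conclusion.} On the event \eqref{rough}, the squares visited by any of our solutions at the times $0,m,2m,\ldots\le n$ form a path. Therefore $\dot h(X)\le-\eps_0X+C\sqrt n$ on $[0,n]$, and
\[
h(X)-h(0)\le-\tfrac12\eps_0X^2+Cn^{3/2}<-\tfrac19\eps_0n^2=-3H\qquad\text{for }n/2\le X\le n.
\]
In the variable $x$ we have $|h'|+|h''|\le Cn^{3/2}/L+C\delta<\delta^{3/5}$. Finally,
\[
h''+\beta F+\delta\zeta(x,h)=(\lambda-\mu)\delta^{4/3}>\delta^{7/5}.\qedhere
\]
\end{proof}

Call a point $a$ \emph{$T$-good} if the solution of \eqref{eq} in $B(a,7R)$, with boundary value $0$ and initial value $(1-q/2)\mathbf 1_{B(a,2R)}$, is at least $1-q/2$ in $B(a,4R)$ for all $t\ge T$. This event depends only on $\eta$ in $B(a,7R)$.

\begin{lemma}\label{local}
There is a deterministic $T=T(\delta)<\infty$ such that $\PP(a\text{ is $T$-good})\to1$ as $\delta\to0$.
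\end{lemma}

\begin{proof}
By stationarity, take $a=0$. Let $e_1,\dots,e_{40R}$ be equally spaced unit vectors. By Lemma \ref{lower} and a union bound, with overwhelming probability $h_{re_i,e_i}$ is a lower arc for all $i$ and all $r\in[R,6R]$. We work on this event. Lemma \ref{glue}(ii), with $\Omega=B(0,r)$ and $a_i=re_i$, gives a continuous family of subsolutions $\underline u_r$, $r\in[R,6R]$. They are all supported in $\overline B(0,6R+w)$.

Let $\widetilde u$ solve \eqref{eq} in $B(0,7R)$ with boundary value $0$ and initial value $\underline u_R$. It increases in time to a stationary solution $\widetilde u_\infty$, which is positive in $B(0,7R)$.

Suppose that $\widetilde u_\infty\ge\underline u_r$ for some $r$. At a contact point in $B(0,7R)$ we would have $\underline u_r>0$. Then a $C^2$ function with $\cE>0$ would touch $\widetilde u_\infty$ from below, which contradicts $\cE[\widetilde u_\infty]=0$. So the inequality is strict on $\overline B(0,6R+w)$. The set of $r\in[R,6R]$ with $\widetilde u_\infty\ge\underline u_r$ is therefore open and closed, and it contains $R$. Hence
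\[
\widetilde u_\infty\ge\underline u_{6R}\ge1-\tfrac32q\qquad\text{in }B(0,5R).
\]
In this ball $\Delta(1-\widetilde u_\infty)\ge\mu_0(1-\widetilde u_\infty)$, with $\mu_0$ as in the proof of Lemma \ref{glue}. The maximum principle gives $1-\widetilde u_\infty\le Cqe^{-R/C}<q/2$ on $\overline B(0,4R)$.

By Dini's theorem, $\widetilde u\ge1-q/2$ on $\overline B(0,4R)$ after a finite time. Since $\underline u_R\le(1-q/2)\mathbf 1_{B(0,2R)}$, the origin is $T$-good for some finite $T$. The events ``$0$ is $T$-good'' increase with $T$, so a sufficiently large deterministic $T(\delta)$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Choose $p<1$ so that the infinite cluster of Bernoulli bond percolation with parameter $p$ has density at least $1-\eps$. Declare an edge of $R\Z^2$ open if both its endpoints are $T$-good. The range of dependence, in lattice units, does not depend on $\delta$. By Lemma \ref{local} and (P1), for small $\delta$ the open edges contain a Bernoulli configuration with parameter $p$. Let $\mathcal K$ be its infinite cluster, choose $a_0\in\mathcal K$, and put $\rho=|a_0|+2R$.

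If $u_0\ge1-\delta^2$ in $B(0,\rho)$, then $u_0\ge1-q/2$ in $B(a_0,2R)$. For neighboring sites $a,a'$ we have $B(a',2R)\subset B(a,4R)$. Suppose that $a\in\mathcal K$ is at graph distance $k$ from $a_0$. By comparison and induction on $k$,
\[
u(t,\cdot)\ge1-q/2\qquad\text{in }B(a,4R)\text{ for all }t\ge(k+1)T.
\]
Put $\gamma=R/(3C_pT)$. By (P3), for all large $t$ this bound holds at time $t$ for every $a\in\mathcal K$ with $|a|\le2\gamma t$. By the ergodic theorem, the squares of side $R$ centered at these sites cover a proportion at least $1-\eps-o(1)$ of $B(0,\gamma t)$. As $q/2<\delta$, the claim follows.
\end{proof}

\section{Appendix}

It remains to prove Lemmas \ref{profile}, \ref{approx} and \ref{constant}.

\begin{proof}[Proof of Lemma \ref{profile}]
Extend $h$ affinely outside $[-w,w]$, and write $\eta$ in the coordinates of the frame. Define
\[
S(x,\xi)=h'(x)^2\phi''(\xi)+\big(F+\delta\eta(x,h(x)+\xi)\big)g(\phi(\xi)),\qquad
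S^\perp=S-\frac{\langle S(x,\cdot),\phi'\rangle}{\|\phi'\|_{L^2}^2}\,\phi'.
\]
Since $\langle\phi'',\phi'\rangle=0$ and $\psi$ decays exponentially,
\begin{equation}\label{proj}
S-S^\perp=\big(\beta F+\delta\zeta(x,h)\big)|\phi'|+O(\delta^{10}).
\end{equation}
The function $S^\perp$ has Lipschitz norm $O(\delta)$, and $|S^\perp|\le C\delta\,\phi(1-\phi)$.

Let $\mathcal L=\partial_\xi^2+f'(\phi)$. On continuous functions that vanish at infinity and are orthogonal to $\phi'$, the semigroup $e^{t\mathcal L}$ decays exponentially in the uniform norm \cite[Section 5.4]{He}. Hence
\[
\Theta=\int_0^\infty e^{t\partial_x^2}e^{t\mathcal L}S^\perp\,dt
\]
satisfies $|\Theta|\le C\delta$ and $\Theta_{xx}+\mathcal L\Theta=-S^\perp$. Schauder estimates give $\|\Theta\|_{C^2}\le C\delta$.

Put $\mu_+=\sqrt{-f'(0)}$, so that $\phi$ is comparable to $e^{-\mu_+\xi}$ for $\xi\ge0$. For large $\xi$ we have $f'(\phi)\le-\mu_+^2/2$, and so $\mathcal Le^{-\mu_+\xi/2}\le-\frac14\mu_+^2e^{-\mu_+\xi/2}$. The maximum principle in a half-plane gives $|\Theta|\le C\delta\sqrt\phi$ for $\xi\ge0$. In the same way, $|\Theta|\le C\delta\sqrt{1-\phi}$ for $\xi\le0$.

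Set $U_h=\phi(\xi)+\Theta(x,\xi)$ with $\xi=y-h(x)$. Then \eqref{tail} holds. In the variables $(x,\xi)$,
\[
\Delta=\partial_x^2-2h'\partial_x\partial_\xi+(1+h'^2)\partial_\xi^2-h''\partial_\xi .
\]
Using $|h'|+|h''|\le\delta^{3/5}$ and Taylor's formula for $f$ and $g$, we obtain
\[
\cE[U_h]=\Theta_{xx}+\mathcal L\Theta+S-h''\phi'+O(\delta^{8/5}).
\]
Together with \eqref{proj}, this is \eqref{resid}. Continuity in $a$ and $h$ follows from the formula for $\Theta$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{approx}]
Write $\Xi_b(s,y)=\Xi(X_0+s,b(s)+y)$. All expectations below are conditional on $\cF_{X_0}$, and constants may depend on $m$ and $K$. Part (ii) is a diffusion approximation of the kind studied in \cite{KP}.

\textbf{Step 1: one trajectory.} Fix $\pi$ and put
\[
I_l(s)=\int_0^s\partial_y^l\Xi_b(s',y_\pi(s'))\,ds',\qquad l=0,1.
\]
The field $\Xi_b$ and its $y$-derivatives are bounded by $CL^{1/2}$, so $|\dot y_\pi|\le CL^{1/2}$. Cut $[0,m]$ into intervals of length $1/L$. The first contributes $O(L^{-1/2})$. On each later interval, replace $y_\pi(s')$ by its value at the left endpoint of the preceding interval. This changes $I_l$ by at most $C$.

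By (A3) and (A4), the resulting integrals over the even-numbered intervals are martingale differences bounded by $CL^{-1/2}$. The same holds for the odd-numbered ones. There are $O(L)$ intervals, so the maximal form of Azuma's inequality gives
\begin{equation}\label{azuma}
\E\exp(\theta\|I_l\|_\infty)\le C(\theta)\qquad\text{for all }\theta>0.
\end{equation}

\textbf{Step 2: proof of (i).} Let $D_\pi=\sup_s|\dot y_\pi(s)-v_0|$. Then $D_\pi\le mK+\|I_0\|_\infty$. A derivative $J$ of $y_\pi$ with respect to a component of $\pi$ solves $\ddot J=\dot I_1J$, with bounded data at time $0$ or at a braking time. With $G=\dot J-I_1J$, this reads
\[
\dot J=G+I_1J,\qquad \dot G=-I_1(G+I_1J).
\]
Put $A=1+\|I_1\|_\infty$. The quantity $|J|+|G|/A$ grows at rate at most $2A$, and therefore $|\nabla_\pi D_\pi|\le Ce^{CA}$.

By \eqref{azuma} and H\"older's inequality, both $e^{\theta D_\pi}$ and its gradient in $\pi$ have bounded moments of every order, uniformly in $\pi$. Morrey's inequality on the box of parameters now gives (i).

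\textbf{Step 3: convergence of the force.} Let $W^\delta(s,y)=\int_0^s\Xi_b(s',y)\,ds'$. The interval $[0,1/L]$ contributes $O(L^{-1/2})$ to $W^\delta$ and to its $y$-derivatives. The rest is a function of $b$ and of a field independent of $\cF_{X_0}$. So it suffices to consider arbitrary sequences $(\delta,e)\to(0,e_0)$ with deterministic $b$ satisfying $|\dot b|\le2\delta^{-1/20}$.

The values of $\Xi_b$ at times more than $1/L$ apart are independent, and $b$ varies by $o(1)$ over a time $1/L$. By \eqref{zeta} and \eqref{cov},
\[
\E\big[W^\delta(s,y)W^\delta(s',y')\big]\to\min(s,s')\,\cC_{e_0}(y-y').
\]
The central limit theorem for bounded, finitely dependent arrays gives convergence of the finite-dimensional distributions to those of $W$. The martingale decomposition of Step 1 gives
\[
\E\big|\partial_y^lW^\delta(s,y)-\partial_y^lW^\delta(s',y)\big|^k\le C_{l,k}|s-s'|^{k/2}\qquad\text{for all }l\ge0,\ k\ge2.
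\]
By Kolmogorov's criterion and Sobolev embedding, $W^\delta\to W$ in law in $C([0,m];C^2_{\rm loc}(\R))$.

\textbf{Step 4: proof of (ii).} Put $\widetilde v=\dot y-W^\delta(s,y)$. Between braking times, \eqref{block} is equivalent to
\begin{equation}\label{pathwise}
\dot y=\widetilde v+W^\delta(s,y),\qquad \dot{\widetilde v}=-\partial_yW^\delta(s,y)\big(\widetilde v+W^\delta(s,y)\big),
\end{equation}
and braking lowers $\widetilde v$ by $k_i$.

This is an ordinary differential system that also makes sense with $W$ in place of $W^\delta$. Almost surely, $|W|+|\partial_yW|$ grows at most like $\log(2+|y|)$, uniformly for $s\le m$. Hence its solutions do not blow up. By the It\^o--Wentzell formula \cite[Theorem 3.3.1]{Ku}, they are the solutions of \eqref{sde}, with $v=\dot y$. In particular, \eqref{pathwise} defines the flow of \eqref{sde} for all data simultaneously.

At such a $W$, the solutions of \eqref{pathwise} depend continuously on the field, uniformly in $\pi$ and $s$. The continuous mapping theorem gives (ii).
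\end{proof}

\begin{proof}[Proof of Lemma \ref{constant}]
\textbf{Step 1: tilt symmetry and a first moment bound.} Write the flow of \eqref{sde} from time $i-1$ to time $i$ as
\[
\Phi_i(y,v)=\big(y+v+A_i(y,v),\ v+B_i(y,v)\big).
\]
These maps are continuous, independent and identically distributed. For fixed $(y_0,v_0)$, the field $\int_0^sW(ds',y+y_0+v_0s')$ is Gaussian with the same covariance as $W$. Subtracting $(y_0+v_0s,v_0)$ from a solution of \eqref{sde} gives a solution for this new field. Hence $(A_i,B_i)$ is a stationary random field in $(y,v)\in\R^2$.

For $j\in\Z^2$, let $\omega_i(j)$ be the largest value of $|v(s)-v(i-1)|$, $i-1\le s\le i$, over the unbraked trajectories that lie in $j+[0,1]^2$ at time $i-1$. Then $|A_i|,|B_i|\le\omega_i(j)$ on this square. Also, $\omega_i(j)$ has the law of $D_1^0$. By Lemma \ref{approx} and Fatou's lemma, each of its exponential moments is bounded uniformly in $e$.

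Consider a braked trajectory starting in $[0,1]^2$, and let $Q_{j^i}=j^i+[0,1)^2$ contain its state just after the braking at time $i$. Given $j^{i-1}$, $\lfloor k_i\rfloor$ and $\omega_i(j^{i-1})$, there are at most $C(1+\omega_i(j^{i-1}))^2$ possibilities for $j^i$. Summing over the sequences $(j^i,\lfloor k_i\rfloor)$ and using independence, we get
\[
\E\sup\exp\Big(\sum_{i=1}^m\omega_i(j^{i-1})-\sum_{i=0}^{m-1}k_i\Big)\le e^{Cm},
\]
where the supremum is over all such trajectories. Consequently,
\begin{equation}\label{expbound}
\E e^{V_m}+\E e^{D_m^0}+\E e^{Y_m^0}\le e^{Cm},
\end{equation}
with $C$ independent of $e$. By Jensen's inequality, $\Lambda^*<\infty$.

The variable $V_m^0$ is centered Gaussian, and $V_m^K$ increases to $V_m$ as $K\to\infty$. Monotone convergence gives the formula for $\Lambda(e)$ in (i). Also $\Lambda(e)\ge0$.

\textbf{Step 2: positivity.} The Fourier transform of $\cC_e$ is $\widehat\Gamma(ke)|\widehat\psi(k)|^2$. As $\widehat\Gamma$ is even, $\cC_{-e}=\cC_e$ and $\Lambda(-e)=\Lambda(e)$. The function $\widehat\Gamma\ge0$ is positive on a nonempty open set, and $\widehat\psi$ is analytic with $\widehat\psi(0)\ne0$. So $\cC_e\not\equiv0$ for some $e$. For this $e$,
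\begin{equation}\label{decor}
\inf_{r\ge r_0}\big(\cC_e(0)-\cC_e(r)\big)>0\qquad\text{for every }r_0>0,
\end{equation}
because $\cC_e$ has a nonnegative spectral density and vanishes at infinity.

Let $(y^0,v^0)$ and $(y^1,v^1)$ be the unbraked trajectories from $(0,0)$ and $(0,-1)$. The difference $v^0-v^1$ is a continuous martingale starting at $1$, with quadratic variation
\[
2\int_0^s\big(\cC_e(0)-\cC_e(y^0-y^1)\big)\,ds'.
\]
Suppose that it is almost surely nonnegative at all integer times, and hence at all times. Then it converges, so its total quadratic variation is finite. But $y^0-y^1$ is then nondecreasing and positive for $s>0$, and \eqref{decor} makes the quadratic variation infinite. This contradiction shows that $\PP(v^1(m)>v^0(m))>0$ for some $m\in\mathbb N$.

The second trajectory is obtained from $(0,0)$ by braking at time $0$. Therefore
\[
\E V_m\ge\E\max\big(v^0(m),v^1(m)\big)=\E\big(v^1(m)-v^0(m)\big)_+>0,
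\]
and (i) is proved.

\textbf{Step 3: braking absorbs a change of one map.} Let $M\ge1$, and let $\Phi,\Phi'$ be continuous maps of the form in Step 1 whose components $A,B$ and $A',B'$ are bounded by $M$. For $S\subset\R^2$, let $\Phi[S]$ be the set of states obtained from a point of $S$ by braking, applying $\Phi$, and braking again. Suppose that every point of $S$ is within distance $1$ of a point of $S'$ in the maximum norm. We claim that
\begin{equation}\label{incl}
\Phi[S]\subset\Phi'[S']+(4M,11M).
\end{equation}
Let $(y,v)$ be obtained by braking from a point of $S$, and let $(y',v')$ be obtained by the same braking from a nearby point of $S'$. The first coordinate of $\Phi'(y',v'-k)$ is at least $y+v-3M$ for $k=0$, and at most $y+v-5M$ for $k=8M$. So it equals $y+v+A(y,v)-4M$ for some $k\in[0,8M]$. For this $k$, the second coordinate is at least $v-10M\ge v+B(y,v)-11M$. A final braking gives \eqref{incl}.

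\textbf{Step 4: concentration.} Let $m$ be large and $M=m^{1/10}$. Truncate the values of $A_i$ and $B_i$ to $[-M,M]$. The truncated fields are still continuous, stationary, independent and identically distributed.

For the truncated system, let $\widehat V_i(S)$ be the supremum of the velocities reachable from $S$ in $i$ steps with braking, and put $\mathsf v_i(S)=\E\widehat V_i(S)$. The function $\mathsf v_i$ is monotone in $S$. By stationarity and independence,
\[
\mathsf v_i\big(S+(y_0,v_0)\big)=\mathsf v_i(S)+v_0 .
\]
If $S_i$ is the set reachable from $S$ in $i$ steps, then
\[
\E[\widehat V_m(S)\mid\Phi_1,\dots,\Phi_i]=\mathsf v_{m-i}(S_i).
\]
By \eqref{incl}, replacing $\Phi_i$ by an independent copy changes the right side by at most $11M$. So this martingale has increments bounded by $11M$. Also by \eqref{incl}, applied to the first step,
\[
\mathsf v_m([0,1]^2)\le\mathsf v_m(\{0\})+11M .
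\]

Let $\mathcal G$ be the event that $\omega_i(j)\le M$ for all $i\le m$ and $|j|\le m^3$. Then $\PP(\mathcal G^c)\le Cm^7e^{-M}$. Consider a truncated trajectory from $[0,1]^2$ whose final velocity is at least $-Mm$. All its velocities lie in $[-2Mm,1+Mm]$, and all its positions are $O(Mm^2)$. On $\mathcal G$ it is therefore a trajectory of the original system. This applies in particular to all unbraked truncated trajectories. Hence, on $\mathcal G$,
\[
\widehat V_m(\{0\})\le V_m,\qquad Y_m^0\le\widehat V_m([0,1]^2).
\]
Off $\mathcal G$ we use $\widehat V_m(\{0\})\le Mm$ and $V_m\ge V_m^0$. This gives $\mathsf v_m(\{0\})\le\E V_m+1\le\Lambda(e)m+1$ for large $m$. Azuma's inequality now yields, for large $m$,
\begin{equation}\label{conc}
\PP\big(Y_m^0>(\Lambda(e)+\eps/2)m\big)\le\PP(\mathcal G^c)+\exp\Big(-\frac{\eps^2m}{CM^2}\Big)\le e^{-M/2}.
\end{equation}

\textbf{Step 5: proof of (ii).} Take $\theta=m^{-19/20}$, so that $\log m\ll\theta m\ll M$. By \eqref{conc}, \eqref{expbound} and H\"older's inequality,
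\[
\E e^{2\theta Y_m^0}\le e^{2\theta(\Lambda(e)+\eps/2)m}+\big(\E e^{Y_m^0}\big)^{2\theta}e^{-M/4}\le2e^{2\theta(\Lambda(e)+\eps/2)m}.
\]
Moreover, \eqref{expbound} gives $\E(1+D_m^0)^4\le Cm^4$. By the Cauchy--Schwarz inequality, the left side of \eqref{annealed} is at most $Cm^3e^{\theta(\Lambda(e)+\eps/2)m}$. For large $m$ this is smaller than the right side.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AP} P. Antal and A. Pisztora, On the chemical distance for supercritical Bernoulli percolation, Ann. Probab. 24 (1996), 1036--1048.
\bibitem{BT} T. Bodineau and A. Teixeira, Interface motion in random media, Comm. Math. Phys. 334 (2015), 843--865.
\bibitem{BA} R. Bruinsma and G. Aeppli, Interface motion and nonequilibrium properties of the random-field Ising model, Phys. Rev. Lett. 52 (1984), 1547--1550.
\bibitem{CDO} L. Courte, P. Dondl and M. Ortiz, A proof of Taylor scaling for curvature-driven dislocation motion through random arrays of obstacles, Arch. Ration. Mech. Anal. 244 (2022), 317--341.
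\bibitem{CDL} J. Coville, N. Dirr and S. Luckhaus, Non-existence of positive stationary solutions for a class of semi-linear PDEs with random coefficients, Netw. Heterog. Media 5 (2010), 745--763.
\bibitem{DDGHS} N. Dirr, P. Dondl, G. Grimmett, A. Holroyd and M. Scheutzow, Lipschitz percolation, Electron. Commun. Probab. 15 (2010), 14--21.
\bibitem{DDS} N. Dirr, P. Dondl and M. Scheutzow, Pinning of interfaces in random media, Interfaces Free Bound. 13 (2011), 411--421.
\bibitem{DY} N. Dirr and N. K. Yip, Pinning and de-pinning phenomena in front propagation in heterogeneous media, Interfaces Free Bound. 8 (2006), 79--109.
\bibitem{DJS} P. Dondl, M. Jesenko and M. Scheutzow, Pinning of interfaces in a random medium with zero mean, Interfaces Free Bound. 23 (2021).
\bibitem{DS} P. Dondl and M. Scheutzow, Positive speed of propagation in a semilinear parabolic interface model with unbounded random coefficients, Netw. Heterog. Media 7 (2012), 137--150.
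\bibitem{DR} R. Ducasse and L. Rossi, Blocking and invasion for reaction-diffusion equations in periodic media, Calc. Var. Partial Differential Equations 57 (2018), 142.
\bibitem{Fe} M. V. Feigel'man, Propagation of a plane front in an inhomogeneous medium, Sov. Phys. JETP 58 (1983), 1076--1077.
\bibitem{FM} P. C. Fife and J. B. McLeod, The approach of solutions of nonlinear diffusion equations to travelling front solutions, Arch. Ration. Mech. Anal. 65 (1977), 335--361.
\bibitem{FI1} J. Fischer and J. Ingmanns, Quantitative homogenization of forced geometric motions through random fields of obstacles, arXiv:2603.12179.
\bibitem{FI2} J. Fischer and J. Ingmanns, A sufficient criterion for ballistic behavior of forced geometric motions in random environment, arXiv:2611.32724.
\bibitem{GLLW} H. Guo, W.-T. Li, R. Liu and Z.-C. Wang, Curved fronts of bistable reaction-diffusion equations in spatially periodic media, Arch. Ration. Mech. Anal. 242 (2021), 1571--1627.
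\bibitem{GW} H. Guo and H. Wang, Curved fronts of bistable reaction-diffusion equations in spatially periodic media: $N\ge2$, arXiv:2501.03815.
\bibitem{He} D. Henry, Geometric Theory of Semilinear Parabolic Equations, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{KP} H. Kesten and G. C. Papanicolaou, A limit theorem for stochastic acceleration, Comm. Math. Phys. 78 (1980), 19--63.
\bibitem{Ku} H. Kunita, Stochastic Flows and Stochastic Differential Equations, Cambridge University Press, 1990.
\bibitem{Lab} R. Labusch, A statistical theory of solid solution hardening, Phys. Status Solidi 41 (1970), 659--669.
\bibitem{La} A. I. Larkin, Effect of inhomogeneities on the structure of the mixed state of superconductors, Sov. Phys. JETP 31 (1970), 784--786.
\bibitem{LO} A. I. Larkin and Yu. N. Ovchinnikov, Pinning in type II superconductors, J. Low Temp. Phys. 34 (1979), 409--428.
\bibitem{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey, Domination by product measures, Ann. Probab. 25 (1997), 71--95.
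\bibitem{LZ} J. Lin and A. Zlato\v s, Stochastic homogenization for reaction-diffusion equations, Arch. Ration. Mech. Anal. 232 (2019), 813--871.
\bibitem{NT} H. Ninomiya and M. Taniguchi, Existence and global stability of traveling curved fronts in the Allen--Cahn equations, J. Differential Equations 213 (2005), 204--233.
\bibitem{SVBO} U. Schulz, J. Villain, E. Br\'ezin and H. Orland, Thermal fluctuations in some random field models, J. Stat. Phys. 51 (1988), 1--27.
\bibitem{X} J. X. Xin, Existence and nonexistence of traveling waves and reaction-diffusion front propagation in periodic media, J. Stat. Phys. 73 (1993), 893--926.
\bibitem{ZZ} Y. P. Zhang and A. Zlato\v s, Quantitative homogenization for combustion in random media, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 41 (2024), 853--876.
\end{thebibliography}

\end{document}
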